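\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Zhat}{\widehat\ZZ}
\newcommand{\OO}{\mathcal O}
\newcommand{\calU}{\mathcal U}
\newcommand{\calY}{\mathcal Y}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
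\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Squarefree discriminants and maximal Galois action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a family of varieties over the complement of a hypersurface $\Delta=0$ in affine space. We prove that the $\ell$-adic Galois image of the fiber above an integral point $u$ is the whole monodromy group of the family once the distance from $u$ to the hypersurface exceeds the powerful part of $\Delta(u)$ by an explicit factor, polynomial in $\ell$. For families of abelian varieties, of any dimension and with any monodromy, we deduce a uniform adelic open image theorem for such fibers. For example, every plane curve over $\QQ$ of even degree $d\geq 4$ and large height, whose discriminant is squarefree and of the expected size, has a Jacobian with Galois image $\GSp_{2g}(\Zhat)$. The proof combines Abhyankar's lemma with the rationality argument of Borel and Dwork.
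\end{abstract}

\maketitle

\section{Introduction}

Let $J$ be the Jacobian of a curve of genus $g\geq 3$ over $\QQ$. Its torsion points give a representation
\[
\rho_J\colon G_\QQ\to \GSp_{2g}(\Zhat)
\]
of $G_\QQ:=\Gal(\Qbar/\QQ)$. Zywina \cite{Zyw15} gave the first explicit curve for which $\rho_J$ is surjective, a plane quartic. His proof uses Frobenius polynomials of that quartic and modular forms whose level is the product of its bad primes, so it must be repeated for each new curve. We will show that maximality can be read off from the discriminant.

For a non-zero integer $N$, let $N^\flat$ be the product of the primes that divide $N$ exactly once. For a form $f$ with integer coefficients, let $\Delta(f)$ be its discriminant, and let $\norm f$ be the maximum of $3$ and the absolute values of its coefficients.

\begin{thm}\label{T:plane}
Fix an even integer $d\geq 4$. Set $g=(d-1)(d-2)/2$ and let $D=3(d-1)^2$ be the degree of the discriminant of ternary forms of degree $d$. There are constants $c,\kappa>0$, depending only on $d$, with the following property. If $f\in\ZZ[x,y,z]$ is a form of degree $d$ with $\Delta(f)\neq 0$ and
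\begin{equation}\label{E:flat}
\Delta(f)^\flat\geq c\,\norm f^{D-1}(\log\norm f)^\kappa,
\end{equation}
then the Jacobian $J$ of the curve $f=0$ satisfies $\rho_J(G_\QQ)=\GSp_{2g}(\Zhat)$.
\end{thm}

A typical discriminant has size about $\norm f^D$. For each $\varepsilon>0$, the theorem covers all but finitely many of the forms whose discriminant is squarefree and exceeds $\norm f^{D-1+\varepsilon}$ in absolute value.

\subsection{The criterion}\label{SS:criterion}

Behind Theorem~\ref{T:plane} is an explicit version of Hilbert's irreducibility theorem. Fix a number field $K$ and a non-constant polynomial $\Delta\in\OO_K[x_1,\ldots,x_n]$. Throughout, $m$ is a positive integer such that the coefficients of $\Delta$ generate the unit ideal of $\OO_K[1/m]$. Define
\[
\calU_m:=\Spec\OO_K[x_1,\ldots,x_n,1/(m\Delta)]
\]
and let $U/K$ be its generic fiber.

Take $u\in\OO_K^n$ with $\Delta(u)\neq0$. For an embedding $\sigma\colon K\hookrightarrow\CC$, let $R_\sigma(u)$ be the distance, in the maximum norm on $\CC^n$, from $\sigma(u)$ to the zero set of $\sigma(\Delta)$. Define
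\[
R(u):=\Big(\prod_\sigma R_\sigma(u)\Big)^{1/[K:\QQ]}\quad\text{and}\quad
Q(u):=\Big(\prod_{v_\p(\Delta(u))\geq 2}N(\p)^{v_\p(\Delta(u))}\Big)^{1/[K:\QQ]}.
\]
When $K=\QQ$, these are the distance from $u$ to the hypersurface $\Delta=0$ and the powerful part of $\Delta(u)$. Let $\norm u$ be the maximum of $3$ and all the $|\sigma(u_i)|$. A representation $\rho$ of $\pi_1(U)$ or $\pi_1(\calU_m)$ specializes at $u$ to a representation $\rho_u$ of $G_K:=\Gal(\Kbar/K)$.

\begin{thm}\label{T:criterion}
Let $\rho\colon\pi_1(\calU_m)\to\GL_r(\ZZ_\ell)$ be any continuous representation. If $u\in\OO_K^n$ satisfies $\Delta(u)\neq0$ and
\[
R(u)>m\,\ell^{6r^2}\,Q(u),
\]
then $\rho_u(G_K)=\rho(\pi_1(\calU_m))$.
\end{thm}

There is no constant depending on $\rho$, $\Delta$ or $K$, and there is no exceptional subvariety. One cannot replace $Q(u)$ by $Q(u)^{1-\varepsilon}$. Indeed, take $\Delta=x$, let $\rho$ describe the action on the $\ell$-power roots of $x$, and take $u=a^\ell$ with $a\geq 2$ an integer. Then $R(u)=Q(u)=u$, and $\rho_u$ has smaller image than $\rho$.

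Theorem~\ref{T:criterion} applies to the cohomology of every smooth proper family. Here is one instance.

\begin{cor}\label{C:hypersurfaces}
Fix integers $k\geq1$ and $d\geq3$. Set $D=(k+2)(d-1)^{k+1}$ and let $r$ be the middle Betti number of a smooth hypersurface of degree $d$ in $\PP^{k+1}$. There is a constant $c>0$, depending only on $k$ and $d$, such that the following hold for every smooth hypersurface $X\subseteq\PP^{k+1}_\QQ$ given by an integral form $f$ of degree $d$.
\begin{enumerate}
\item[(i)] For each prime $\ell$ with $\Delta(f)^\flat\geq c\,\ell^{6r^2+1}\norm f^{D-1}$, the image of $G_\QQ$ acting on $H^k(X_{\Qbar},\ZZ_\ell)$ is the full arithmetic monodromy group of the universal family.
\item[(ii)] If $k=2$, $d\geq4$ and $\Delta(f)^\flat\geq c\,\norm f^{D-1}$, then $X_{\Qbar}$ has Picard number $1$.
\end{enumerate}
\end{cor}

\subsection{Abelian varieties}

For abelian varieties we can treat all primes $\ell$ at once. Let $A\to U$ be an abelian scheme of relative dimension $g\geq1$, and let
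\[
\rho_A\colon\pi_1(U)\to\GL_{2g}(\Zhat)
\]
describe its torsion. Set $\Gamma:=\rho_A(\pi_1(U))$ and $\Gamma^\geo:=\rho_A(\pi_1(U_{\Kbar}))$. The specialization $\rho_{A,u}$ is the Galois representation of the fiber $A_u$. For a subgroup $H$ of $\GL_{2g}(\Zhat)$, we write $H_\ell$ for its image in $\GL_{2g}(\ZZ_\ell)$.

\begin{thm}\label{T:abelian}
There is a constant $c>0$ depending on the family, and a constant $\kappa>0$ depending only on $g$, such that the following hold for every $u\in\OO_K^n$ with $\Delta(u)\neq0$ and
\begin{equation}\label{E:hypothesis}
R(u)\geq c\,(\log\norm u)^\kappa\,Q(u).
\end{equation}
\begin{enumerate}
\item[(i)] For every prime $\ell$, the group $\rho_{A,u}(G_K)_\ell$ contains all the pro-$\ell$ subgroups of $\Gamma^\geo_\ell$.
\item[(ii)] We have $[\Gamma:\rho_{A,u}(G_K)]\leq c$.
\end{enumerate}
\end{thm}

Thus the analogue of Serre's uniformity question has a positive answer for the fibers satisfying (\ref{E:hypothesis}). We assume nothing about the dimension, the monodromy group or the way in which the family degenerates.

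\begin{cor}\label{C:hyperelliptic}
Fix $g\geq2$ and set $D=4g+2$. There are constants $c,\kappa>0$ such that for every integral binary form $f$ of degree $2g+2$ satisfying $\Delta(f)\neq 0$ and (\ref{E:flat}), the Jacobian of $y^2=f(x,1)$ has $\ell$-adic Galois image $\GSp_{2g}(\ZZ_\ell)$ for all odd primes $\ell$.
\end{cor}

\begin{remark}
A positive proportion of binary forms have squarefree discriminant \cite{BSW}, and (\ref{E:flat}) holds for all of these outside a set of density $0$. For ternary forms the analogous statement is expected; see \cite{Poo03} for the squarefree sieve under the $abc$ conjecture. We do not prove it here. We also do not obtain uniformity for \emph{all} fibers, since our method says nothing when $R(u)\leq Q(u)$. For families other than abelian schemes, it only reaches the primes $\ell$ up to a power of $R(u)/Q(u)$.
\end{remark}

\subsection{Earlier work}

Theorem~\ref{T:abelian}(ii) was proved by Zywina \cite{Zyw23} for a set of points $u$ of density $1$. This followed the work of Duke \cite{Duk97} on elliptic curves, and that of Landesman, Swaminathan, Tao and Xu \cite{LSTX} on families with big symplectic monodromy. These proofs use the large sieve and do not tell us which fibers are good. Hall's theorem \cite{Hal11} applies to individual abelian varieties with a nodal degeneration, but only for $\ell$ beyond a bound that grows with the height.

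For a fixed $\ell$ and a one-dimensional base, Cadoret and Tamagawa \cite{CT12} bound the index away from finitely many points, which their proof does not determine. The existence of fibers with generic Picard number is due to Terasoma \cite{Ter85} for complete intersections; see \cite{MP12} for general families. Turcas \cite{Tur26} has recently deduced uniformity for all non-CM elliptic curves from the Bombieri--Lang conjecture, a proof of which has been announced (cf.~\cite[\S1.4]{Tur26}). We make no use of that conjecture.

\subsection{Overview}

Theorem~\ref{T:criterion} has an elementary model. If a monic integral polynomial factors as $f_1f_2$, then its discriminant is divisible by the square of the resultant of $f_1$ and $f_2$. So either the discriminant has a large square factor, or the resultant is small and $f_1$ and $f_2$ come close to sharing a complex root.

In general, if $\rho_u$ has small image, then $u$ lifts to a rational point of a non-trivial cover of $\calU_m$; see \S\ref{S:background}. We expand the functions on the cover as power series about this point. In \S\ref{S:tame}, we show that the coefficients are integral at the primes not dividing $m\Delta(u)$. The key observation is that they remain integral at the primes $\p\nmid m$ dividing $\Delta(u)$ exactly once, although the residue polydisc then meets the branch locus. In \S\ref{S:wild}, we bound the denominators at all other primes in terms of the order of the monodromy group. Since the series converge on complex polydiscs of radius $R_\sigma(u)$, the product formula forces them to be polynomials. This gives a contradiction in \S\ref{S:rationality}.

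For abelian varieties, the primes $\ell$ larger than a power of $\log\norm u$ are treated in \S\ref{S:large}. The different primes are put together in \S\ref{S:abelian}, and the applications are deduced in \S\ref{S:applications}.

\begin{remark}
The use of Borel--Dwork rationality to control fundamental groups of arithmetic surfaces goes back to Harbater \cite{Har88}, Ihara \cite{Iha94} and Bost \cite{Bos99}. Power series were used by Sprind\v zuk, Bombieri and D\`ebes to find explicit Hilbert sets for a fixed cover, cf.~\cite{Deb86}. The relation between inertia in a specialization and contact with the branch locus is as in Beckmann \cite{Bec91}. The Frattini argument of \S\ref{S:background} is Serre's \cite[\S10.6]{Ser97}, and estimates like the one in \S\ref{S:wild} are due to Dwork and Robba \cite{DR79}.

Theorem~\ref{T:criterion} and Corollary~\ref{C:hypersurfaces} use only classical results. The statements on abelian varieties also use Zywina's effective open image theorem \cite{Zyw19} and the recent zero-free half-plane for Dedekind zeta functions \cite{Liu26}; see Remark~\ref{R:congruence} for what remains without the latter.
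\end{remark}

\section{Background and a surjectivity criterion}\label{S:background}

Keep the notation of \S\ref{SS:criterion} and fix $u\in\OO_K^n$ with $\Delta(u)\neq0$. We suppress base points, so $\rho_u$ is defined up to conjugation by the image of $\rho$. Since $\calU_m$ is normal, the map $\pi_1(U)\to\pi_1(\calU_m)$ is surjective.

\subsection{Finite covers}

The \defi{geometric monodromy group} of a finite \'etale cover $\calY\to\calU_m$ is the image of $\pi_1(U_{\Kbar})$ in the group of permutations of a geometric fiber. The following proposition will be proved in \S\S\ref{S:tame}--\ref{S:rationality}.

\begin{prop}\label{P:covers}
Let $\calY\to\calU_m$ be a connected finite \'etale cover of degree at least $2$, and let $\gamma$ be the order of its geometric monodromy group. If $R(u)>m\gamma^2Q(u)$, then there is no point of $\calY(K)$ above $u$.
\end{prop}

\subsection{Frattini subgroups}

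The \defi{Frattini subgroup} $\Phi(G)$ of a profinite group $G$ is the intersection of its maximal proper open subgroups. If $N$ is a closed normal subgroup of $G$, then $\Phi(N)\subseteq\Phi(G)$, cf.~\cite[\S22.1]{FJ}.

\begin{prop}\label{P:profinite}
Let $\rho\colon\pi_1(\calU_m)\to G$ be a continuous surjection onto a profinite group and let $G^\geo$ be the image of $\pi_1(U_{\Kbar})$. If $\Phi(G^\geo)$ is open in $G^\geo$ and
\[
R(u)>m\,[G^\geo:\Phi(G^\geo)]^2\,Q(u),
\]
then $\rho_u(G_K)=G$.
\end{prop}
\begin{proof}
Otherwise $\rho_u(G_K)$ lies in a maximal proper open subgroup $M$ of $G$. The set $G/M$ corresponds to a connected finite \'etale cover of $\calU_m$ of degree at least $2$, and the trivial coset gives a $K$-point above $u$. Since $G^\geo$ is normal in $G$, the group $\Phi(G^\geo)$ lies in every conjugate of $M$ and thus acts trivially on $G/M$. The geometric monodromy group of the cover therefore has order at most $[G^\geo:\Phi(G^\geo)]$. This contradicts Proposition~\ref{P:covers}.
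\end{proof}

\subsection{Proof of Theorem~\ref{T:criterion}}

By Proposition~\ref{P:profinite}, it suffices to show that $[G:\Phi(G)]\leq\ell^{3r^2}$ for every closed subgroup $G$ of $\GL_r(\ZZ_\ell)$. The subgroup $N:=G\cap(I+\ell^2M_r(\ZZ_\ell))$ is normal in $G$ and has index at most $\ell^{2r^2}$. The group $I+\ell^2M_r(\ZZ_\ell)$ is a powerful pro-$\ell$ group with $r^2$ generators, so each of its closed subgroups can be topologically generated by $r^2$ elements \cite[Theorems~3.8 and 5.2]{DDMS}. Hence $[N:\Phi(N)]\leq\ell^{r^2}$. The bound follows since $\Phi(N)\subseteq\Phi(G)$. \qed

\subsection{Taylor expansions}\label{SS:taylor}

We now set up the proof of Proposition~\ref{P:covers}. Let $Y\to U$ be the generic fiber of the cover; it is connected since $\calY$ is normal and connected. Suppose that $y_0\in Y(K)$ lies above $u$.

Set $z:=x-u=(z_1,\ldots,z_n)$. Since the cover is \'etale, there is a unique homomorphism of $\OO(U)$-algebras
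\[
\varphi\colon\OO(Y)\to K[[z]]
\]
whose constant term is evaluation at $y_0$. Fix an element $h\in\OO(\calY)$ that is \emph{integral over $\OO_K[x]$}, and write
\[
\varphi(h)=\sum_\alpha a_\alpha z^\alpha.
\]
Here $\alpha=(\alpha_1,\ldots,\alpha_n)$ runs over multi-indices, and we set $|\alpha|:=\sum_i\alpha_i$. We shall bound the $a_\alpha$ at every place of $K$.

\section{Good primes and simple prime divisors}\label{S:tame}

\begin{lemma}\label{L:tame}
Let $\p\nmid m$ be a prime of $\OO_K$ with $v_\p(\Delta(u))\leq1$. Then $v_\p(a_\alpha)\geq0$ for all $\alpha$.
\end{lemma}
\begin{proof}
Let $W$ be the valuation ring of the completed maximal unramified extension of $K_\p$, and let $\varpi$ be a uniformizer. The ring $B:=W[[z]]$ is regular, local and strictly Henselian. Set $\delta:=\Delta(u+z)\in B$. Since $m\in B^\times$, we may pull $\calY$ back to a finite \'etale cover $\calY'$ of $\Spec B[1/\delta]$. The point $y_0$ gives a $W[1/\varpi]$-point of $\calY'$ above $z=0$. Let $\calY_0$ be the connected component containing it. We claim that $\calY_0$ has degree $1$.

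If $v_\p(\Delta(u))=0$, then $\delta$ is a unit, and the claim holds because $B$ is strictly Henselian.

Now suppose that $v_\p(\Delta(u))=1$. Then $\delta,z_1,\ldots,z_n$ generate the maximal ideal of $B$, so $B/(\delta)$ is regular and in particular is a domain. It has characteristic $0$. Otherwise $\delta$ would be a unit multiple of $\varpi$, and then $\p$ would divide every coefficient of $\Delta$, contrary to our assumption on $m$. The cover $\calY_0$ is thus tamely ramified along the regular divisor $\delta=0$. By Abhyankar's lemma \cite[XIII, Corollaire~5.3]{SGA1}, it is given by an equation $T^e=\delta$ with $e\geq1$. It has a $W[1/\varpi]$-point above $z=0$, so $\delta(0)=\Delta(u)$ is an $e$-th power in $W[1/\varpi]$. Since $\Delta(u)$ has valuation $1$, we have $e=1$. This proves the claim.

The component $\calY_0$ now gives a homomorphism
\[
\OO(\calY)\to B[1/\delta]\subseteq W[1/\varpi][[z]]
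\]
whose constant term is evaluation at $y_0$. It agrees with $\varphi$ by the uniqueness of lifts along \'etale maps. So $\varphi(h)$ lies in $B[1/\delta]$ and is integral over $B$. Since $B$ is normal, we have $\varphi(h)\in B$.
\end{proof}

\section{The remaining primes}\label{S:wild}

Fix any rational prime $p$ and any embedding $K\hookrightarrow\CC_p$, with $|p|_p=1/p$. In this section, we prove the following bound, in which the rate of growth depends on the cover only through $\gamma$.

\begin{lemma}\label{L:wild}
There is a constant $C$ such that $|a_\alpha|_p\leq C\,|\gamma^2\Delta(u)|_p^{-|\alpha|}$ for all $\alpha$.
\end{lemma}

\subsection{Derivatives at the Gauss point}

Let $F$ be the completion of $\CC_p(t_1,\ldots,t_n)$ with respect to the Gauss norm $|\cdot|$. Its value group $|\CC_p^\times|_p$ is divisible. The derivations $\partial/\partial t_i$ extend to $F$ by continuity. They and the absolute value then extend uniquely to each finite extension of $F$.

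\begin{lemma}\label{L:gauss}
Let $E/F$ be a finite Galois extension whose degree divides $\gamma$. For all $f\in E$ and all $\alpha$, we have $|\partial^\alpha f/\alpha!|\leq|\gamma|_p^{-2|\alpha|}\,|f|$.
\end{lemma}
\begin{proof}
Taylor's formula defines a ring homomorphism
\[
\tau\colon E\to E[[s_1,\ldots,s_n]],\qquad f\mapsto\sum_\alpha\frac{\partial^\alpha f}{\alpha!}\,s^\alpha.
\]
For $0<\lambda\leq1$, set $\norm{\sum c_\alpha s^\alpha}_\lambda:=\sup_\alpha|c_\alpha|\lambda^{|\alpha|}$. The series of finite norm form a ring on which the norm is multiplicative; apply Gauss's lemma for radii less than $\lambda$ and pass to the limit. Say that an intermediate field $L$ of $E/F$ \defi{has radius $\lambda$} if $\norm{\tau f}_\lambda=|f|$ for all $f\in L$. It then also has every smaller radius. We must show that $E$ has radius $|\gamma|_p^2$.

We will use the following principle. If $L$ has radius $\lambda$ and $\theta\in E$ satisfies $\norm{\tau\theta}_\lambda<\infty$, then $L(\theta)$ has radius $\lambda$. Indeed, $f\mapsto\norm{\tau f}_\lambda$ is then an absolute value on $L(\theta)$ extending that of the complete field $L$, and there is only one such extension.

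The field $F$ has radius $1$. For a non-zero polynomial $f$, it is clear that $\tau f=f\cdot(1+w)$ where $w$ has no constant term and $\norm w_1\leq1$. The same then holds for $1/f$, hence for all rational functions, and hence for all of $F$ by continuity.

Let $E_0$ be the inertia field of $E/F$ and let $\OO_0$ be its valuation ring. We have $E_0=F(\theta)$, where $\theta$ is a root of a monic polynomial $P$ over the valuation ring of $F$ with $P'(\theta)\in\OO_0^\times$. The polynomial $\tau(P)$ has coefficients in $\OO_0[[s]]$. By Hensel's lemma, its unique root in $E[[s]]$ with constant term $\theta$ lies in $\OO_0[[s]]$. This root is $\tau\theta$, so $E_0$ has radius $1$.

Since the value group of $F$ is divisible, the inertia group $\Gal(E/E_0)$ is a $p$-group, cf.~\cite[II \S9]{Neu}. Let $p^a$ be its order, which divides $\gamma$. The field $F$ contains the $p$-th roots of unity, so $E/E_0$ is a tower of $a$ extensions of the form $L(\theta)/L$ with $\theta^p=f\in L^\times$. Suppose that $L$ has radius $\lambda$ and set $\lambda':=|p|_p^2\lambda$. Write $\tau f=f\cdot(1+w)$. Then $w$ has no constant term and $\norm w_\lambda\leq1$, so $\norm w_{\lambda'}\leq|p|_p^2$. We have
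\[
\tau\theta=\theta\sum_{j\geq0}\binom{1/p}{j}w^j\qquad\text{and}\qquad
\Big|\binom{1/p}{j}\Big|_p=|p^j\,j!|_p^{-1}\leq|p|_p^{-2j}.
\]
Therefore $\norm{\tau\theta}_{\lambda'}\leq|\theta|$, and $L(\theta)$ has radius $\lambda'$. After $a$ steps we find that $E$ has radius $|p|_p^{2a}\geq|\gamma|_p^2$.
\end{proof}

\subsection{Proof of Lemma~\ref{L:wild}}

Introduce coordinates $t$ by $z=\Delta(u)\,t$. The polynomial
\[
\delta(t):=\Delta\big(u+\Delta(u)t\big)/\Delta(u)
\]
has coefficients in $\OO_K$ and constant term $1$, so $|\delta|=|\delta(0)|_p=1$. The coordinate ring of $U_{\CC_p}$ is $B:=\CC_p[t,1/\delta]$. It follows that
\begin{equation}\label{E:maximum}
|b(0)|_p\leq|b|\qquad\text{for all }b\in B.
\end{equation}

Let $B'$ be the coordinate ring of the connected component of $Y_{\CC_p}$ containing $y_0$. It is finite \'etale over $B$, so the derivations $\partial/\partial t_i$ extend to it. The Galois closure of its fraction field over $\CC_p(t)$ has degree dividing $\gamma$. Let $E$ be a compositum of this Galois closure with $F$. Then $E/F$ is Galois of degree dividing $\gamma$. Each $B$-embedding $\iota\colon B'\hookrightarrow E$ commutes with the derivations.

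Take any $f\in B'$. The polynomial $\prod_\iota(X-\iota(f))$ has coefficients in $B$, and its specialization at $t=0$ has $f(y_0)$ as a root. By (\ref{E:maximum}), we deduce that
\[
|f(y_0)|_p\leq\max_\iota|\iota(f)|.
\]
Apply this with $f=\partial^\alpha h/\alpha!$, where the derivatives are taken with respect to $t$. Its value at $y_0$ is $a_\alpha\Delta(u)^{|\alpha|}$. Lemma~\ref{L:gauss} gives
\[
|a_\alpha|_p\,|\Delta(u)|_p^{|\alpha|}\leq|\gamma|_p^{-2|\alpha|}\max_\iota|\iota(h)|,
\]
which is the desired bound. \qed

\section{Proof of Proposition~\ref{P:covers}}\label{S:rationality}

We continue with the notation of \S\ref{SS:taylor}. Since $R(u)>m\gamma^2Q(u)$, we can choose real numbers $0<r_\sigma<R_\sigma(u)$ with
\begin{equation}\label{E:radii}
\prod_\sigma r_\sigma>\big(m\gamma^2Q(u)\big)^{[K:\QQ]}.
\end{equation}
The open polydisc of radius $R_\sigma(u)$ about $\sigma(u)$ is simply connected and contains no zero of $\sigma(\Delta)$. The cover thus has a holomorphic section over it through $\sigma(y_0)$. Cauchy's estimate gives a constant $C_\sigma$ such that $|\sigma(a_\alpha)|\leq C_\sigma r_\sigma^{-|\alpha|}$ for all $\alpha$.

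Let $T$ be the finite set of primes $\p$ for which $\p\mid m$ or $v_\p(\Delta(u))\geq2$. A prime of $T$ that divides $\Delta(u)$ exactly once must divide $m$, so
\[
\prod_{\p\in T}N(\p)^{v_\p(\gamma^2\Delta(u))}\leq\big(m\gamma^2Q(u)\big)^{[K:\QQ]}.
\]
Suppose that $a_\alpha\neq0$. Apply the product formula, using Lemma~\ref{L:wild} at the primes in $T$ and Lemma~\ref{L:tame} at all other primes. We obtain
\[
1=\prod_\sigma|\sigma(a_\alpha)|\cdot\prod_\p N(\p)^{-v_\p(a_\alpha)}
\leq C'\bigg(\frac{(m\gamma^2Q(u))^{[K:\QQ]}}{\prod_\sigma r_\sigma}\bigg)^{|\alpha|},
\]
where $C'$ does not depend on $\alpha$. By (\ref{E:radii}), this bounds $|\alpha|$. Hence $\varphi(h)$ is a polynomial.

Every element of $\OO(\calY)$ becomes integral over $\OO_K[x]$ after multiplication by a power of $m\Delta$. Therefore $\varphi$ maps $\OO(Y)$ into $K[x,1/\Delta]=\OO(U)$, and so defines a section of $Y\to U$. A connected finite \'etale cover with a section has degree $1$. This contradiction shows that $y_0$ does not exist. \qed

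\medskip
This also completes the proof of Theorem~\ref{T:criterion}.

\section{Large primes}\label{S:large}

Now let $A\to U$ be an abelian scheme of relative dimension $g$. Choose $m$ so that it extends to an abelian scheme over $\calU_m$. The $\ell$-adic part of $\rho_A$ then factors through $\pi_1(\calU_{m\ell})$. For $u\in\OO_K^n$ with $\Delta(u)\neq0$, set $H:=\rho_{A,u}(G_K)$. By Theorem~\ref{T:criterion},
\begin{equation}\label{E:small}
H_\ell=\Gamma_\ell\qquad\text{whenever}\qquad R(u)>m\,\ell^{24g^2+1}\,Q(u).
\end{equation}
In this section and the next, the constants $c_i$ and all implicit constants may depend on the family but not on $u$. The exponents $\kappa_i$ depend only on $g$.

\subsection{Results that we will use}

For an abelian variety $B/K$ of dimension $g$, let $G_{B,\ell}\subseteq\GL_{2g,\QQ_\ell}$ be the Zariski closure of its $\ell$-adic Galois image. Its identity component is reductive, with rank independent of $\ell$. We call a prime $\q$ of good reduction \defi{generic} for $B$ if the roots of its Frobenius polynomial generate a free abelian subgroup of $\CC^\times$ of this rank. Let $h(B)$ be the stable Faltings height.

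\begin{enumerate}
\item[(A)] (Zywina \cite[Theorem~1.2]{Zyw19}.) There are constants $c_1,\kappa_1$ depending only on $g$, and $c_2$ depending only on $g$ and $K$, with the following property. If $\q$ is generic for $B$ and
\[
\ell\geq c_1\max\{[K:\QQ],\,h(B),\,N(\q)\}^{\kappa_1},
\]
then the $\ell$-adic Galois image of $B$ has index at most $c_2$ in $G_{B,\ell}(\QQ_\ell)\cap\GL_{2g}(\ZZ_\ell)$.
\item[(B)] (Hui \cite{Hui12}; see also Cadoret \cite{Cad15}.) If $H_\ell$ is open in $\Gamma_\ell$ for one prime $\ell$, then it is open for every prime $\ell$.
\item[(C)] (Liu \cite[Theorem~17.1]{Liu26}.) There is an absolute constant $\vartheta<1$ such that no Dedekind zeta function has a zero with real part greater than $\vartheta$. For the related work of OpenAI and of Cureton and Thorner, see \cite{FSW}.
\end{enumerate}

We use (C) through the effective Chebotarev density theorem, cf.~\cite{LO77} and \cite{FSW}. Let $L/K$ be a Galois extension of bounded degree and absolute discriminant $d_L$. By (C), the error term in that theorem is $O(X^{\vartheta+\varepsilon}\log|3d_L|)$. So there is an absolute $\kappa_0$ such that each conjugacy class of $\Gal(L/K)$ is the Frobenius class of $\gg X/\log X$ primes of norm at most $X$, once $X$ exceeds a constant times $(\log|3d_L|)^{\kappa_0}$.

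\subsection{A small generic prime}

\begin{lemma}\label{L:generic}
If $H_3=\Gamma_3$, then $A_u$ has a generic prime $\q$ with $N(\q)\ll(\log\norm u)^{\kappa_2}$.
\end{lemma}
\begin{proof}
We first recall Serre's finiteness argument for Frobenius tori. Let $\pi_1,\ldots,\pi_{2g}$ be the Frobenius eigenvalues of a $g$-dimensional abelian variety over a finite field of characteristic $p$. By the product formula and Kronecker's theorem, $\prod_i\pi_i^{b_i}$ is a root of unity if and only if its valuation is zero at every place above $p$. The normalized valuations of the $\pi_i$ are slopes of the Newton polygon, so they lie in a finite set depending only on $g$. Hence there is a finite set $\mathcal L$ of sublattices of $\ZZ^{2g}$, depending only on $g$, which contains the lattice of multiplicative relations among the $\pi_i$ whenever they generate a torsion-free group.

Let $r$ be the rank of the Zariski closure of $\Gamma_3$; this closure is $G_{A_u,3}$ by assumption. Consider the variety of monic polynomials of degree $2g$ with non-zero constant term. Let $Z$ be the set of those whose roots, in some order, satisfy all the relations in a member of $\mathcal L$ of rank greater than $2g-r$. It is a closed subvariety of dimension less than $r$. The characteristic polynomials of the elements of any open subgroup of $\Gamma_3$ have Zariski closure of dimension at least $r$. So there is a $\beta\in\Gamma_3$, with $\beta\equiv I\pmod3$, whose characteristic polynomial is not in $Z$. Choose $j\geq1$ so that the same is true of every matrix congruent to $\beta$ modulo $3^j$. Neither $\beta$ nor $j$ depends on $u$.

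Let $\q\nmid3m\Delta(u)$ be a prime whose Frobenius element is conjugate to $\beta$ modulo $3^j$. Its eigenvalues lie in the torsion-free group $1+3\overline{\ZZ}_3$. The group they generate has rank at least $r$ by the choice of $Z$. It has rank at most $r$ since the Frobenius element lies in $G_{A_u,3}$. So $\q$ is generic.

The field $L:=K(A_u[3^j])$ has bounded degree and is unramified over $K$ away from $3m\Delta(u)$. Hence $\log|3d_L|\ll\log\norm u$. Since $H_3=\Gamma_3$, the reduction of $\beta$ lies in $\Gal(L/K)$. Only $O(\log\norm u)$ primes divide $3m\Delta(u)$, so the lemma follows from the form of the Chebotarev theorem given above.
\end{proof}

\subsection{The geometric monodromy group}\label{SS:geometric}

Fix an embedding $\Kbar\hookrightarrow\CC$. We may identify $\Gamma^\geo$ with the closure of the topological monodromy group $\Lambda\subseteq\GL_{2g}(\ZZ)$, which is finitely generated. The identity component $S$ of the Zariski closure of $\Lambda$ is a semisimple group over $\QQ$ by \cite[\S4.2]{Del71}. Let $\widetilde S$ be its simply connected cover. For all large $\ell$, it extends to a semisimple group scheme over $\ZZ_\ell$; let $P_\ell$ be the image of $\widetilde S(\ZZ_\ell)$ in $\GL_{2g}(\ZZ_\ell)$.

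There is an integer $b\geq\max\{7,c_2\}$ and a subgroup $\Lambda_0\subseteq\Lambda$ of index at most $b$ such that the following hold for all primes $\ell>b$.
\begin{enumerate}
\item[(a)] The closure of $\Lambda_0$ in $\GL_{2g}(\ZZ_\ell)$ is $P_\ell$.
\item[(b)] Every finite simple quotient of $P_\ell$ is of Lie type in characteristic $\ell$.
\end{enumerate}
Indeed, a finite index subgroup of $\Lambda$ lifts to $\widetilde S(\QQ)$, and (a) is the strong approximation theorem of Weisfeiler \cite{Wei84} and Nori \cite{Nor87}. Property (b) holds because $\widetilde S(\ZZ_\ell)$ is topologically perfect and is an extension of $\widetilde S(\FF_\ell)$ by a pro-$\ell$ group.

By (b), the group $P_\ell$ has no proper closed subgroup of index less than $\ell$. By (a), we have $[\Gamma_\ell^\geo:P_\ell]<\ell$, so $P_\ell$ contains every pro-$\ell$ subgroup of $\Gamma^\geo_\ell$. We are free to increase $b$.

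\begin{prop}\label{P:large}
There are constants $c_3$ and $\kappa_3$ such that if $H_3=\Gamma_3$, then $H_\ell\supseteq P_\ell$ for all primes $\ell>\max\{b,\,c_3(\log\norm u)^{\kappa_3}\}$.
\end{prop}
\begin{proof}
The comparison between the Faltings height and a Weil height on the moduli space gives $h(A_u)\ll\log\norm u$. By Lemma~\ref{L:generic}, we can thus choose $c_3$ and $\kappa_3$ so that (A) applies to $A_u$ for all $\ell$ in the given range. By (B), the group $G_{A_u,\ell}$ contains $S_{\QQ_\ell}$. Hence $P_\ell$ is a subgroup of $G_{A_u,\ell}(\QQ_\ell)\cap\GL_{2g}(\ZZ_\ell)$, and (A) gives $[P_\ell:P_\ell\cap H_\ell]\leq c_2<\ell$. This index must then be $1$.
\end{proof}

\begin{remark}\label{R:congruence}
The result (C) is used only in Lemma~\ref{L:generic}. Fix a point $u_0$ for which $H_3=\Gamma_3$, and a prime $\q\nmid m\Delta(u_0)$ that is generic for $A_{u_0}$. Then $\q$ is generic for $A_u$ whenever $u\equiv u_0\pmod\q$. For these points $u$, Theorem~\ref{T:abelian} holds without appeal to (C).
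\end{remark}

\section{Proof of Theorem~\ref{T:abelian}}\label{S:abelian}

By Larsen and Pink \cite[Theorem~0.2]{LP11}, there is a constant $j_0$, depending only on $g$, such that each non-abelian simple subquotient of any $\GL_{2g}(\FF_p)$ has order at most $j_0$ or is of Lie type in characteristic $p$. Increase $b$ so that $b\geq j_0$.

Set $\kappa:=(24g^2+1)\kappa_3$. If $c$ is large enough, then (\ref{E:hypothesis}) and (\ref{E:small}) show that $H_\ell=\Gamma_\ell$ for all $\ell\leq\max\{b,\,c_3(\log\norm u)^{\kappa_3}\}$. This includes $\ell=3$, so Proposition~\ref{P:large} applies to all the remaining primes. We conclude that
\begin{equation}\label{E:each}
H_\ell=\Gamma_\ell\ \text{ for all }\ell\leq b,\qquad\text{and}\qquad H_\ell\supseteq P_\ell\ \text{ for all }\ell>b.
\end{equation}
Part (i) follows from this and \S\ref{SS:geometric}.

We now prove (ii); for a similar passage from single primes to the adelic image, see \cite{Zyw23}. Let $H^{(\ell)}$ be the image of $H$ in $\prod_{p\neq\ell}\GL_{2g}(\ZZ_p)$ and let $N_\ell$ be the kernel of $H\to H^{(\ell)}$. We view $N_\ell$ as a closed normal subgroup of $H_\ell$. By Goursat's lemma, $H_\ell/N_\ell$ is a quotient of $H^{(\ell)}$.

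\begin{lemma}\label{L:large kernel}
For $\ell>b$, we have $N_\ell\supseteq P_\ell$.
\end{lemma}
\begin{proof}
Suppose not. By (\ref{E:each}) and (b), a simple group $\Sigma$ of Lie type in characteristic $\ell$ is then a subquotient of $H_\ell/N_\ell$, and hence of $H^{(\ell)}$. Since $\Sigma$ is simple and non-abelian, it is a subquotient of $\GL_{2g}(\FF_p)$ for some $p\neq\ell$. We have $|\Sigma|\geq\ell>j_0$, so $\Sigma$ is also of Lie type in characteristic $p$. This is impossible, since isomorphisms between simple groups of Lie type in different characteristics involve only characteristics at most $7$.
\end{proof}

\begin{lemma}\label{L:small kernel}
For $\ell\leq b$, the group $N_\ell$ contains an open subgroup $V_\ell$ of $\Gamma^\geo_\ell$ that does not depend on $u$.
\end{lemma}
\begin{proof}
By Jordan's theorem, there is an integer $e\geq1$, depending only on $g$, such that every finite subgroup of $\GL_{2g}$ over a field of characteristic $0$ satisfies the identity $[x^e,y^e]=1$. For $p\neq\ell$, the pro-$\ell$ subgroups of $\GL_{2g}(\ZZ_p)$ are finite. So this identity holds in the Sylow pro-$\ell$ subgroups of $H^{(\ell)}$, and hence in all pro-$\ell$ subgroups of its quotient $H_\ell/N_\ell$.

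Define the pro-$\ell$ group $\Pi:=\Gamma_\ell^\geo\cap(I+\ell^2M_{2g}(\ZZ_\ell))$; it lies in $H_\ell$ by (\ref{E:each}). Let $V_\ell$ be the closed normal subgroup of $\Pi$ generated by the $[x^e,y^e]$ with $x,y\in\Pi$. We have just shown that $V_\ell\subseteq N_\ell$.

The $\ell$-adic Lie algebra of $\Pi$ lies in that of $S_{\QQ_\ell}$, and the two have the same derived algebra by Zariski density. Since $S$ is semisimple, they are equal. The Lie algebra of $\Pi/V_\ell$ is an abelian quotient of this semisimple Lie algebra, so it is zero. Thus $V_\ell$ is open.
\end{proof}

Since $H$ is closed, the two lemmas show that it contains
\[
V:=\prod_{\ell\leq b}V_\ell\times\prod_{\ell>b}P_\ell.
\]
The elements of $\Lambda_0$ that lie in $V_\ell$ for all $\ell\leq b$ form a subgroup of finite index in $\Lambda$, and they all lie in $V$. So $V\cap\Gamma^\geo$ has finite index in $\Gamma^\geo$. Finally, we have $\Gamma=H\cdot\Gamma^\geo$ because $u$ is a $K$-rational point of $U$. Therefore
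\[
[\Gamma:H]=[\Gamma^\geo:H\cap\Gamma^\geo]\leq[\Gamma^\geo:V\cap\Gamma^\geo].
\]
The right hand side does not depend on $u$, so (ii) follows after increasing $c$. \qed

\section{Proof of Theorem~\ref{T:plane} and the corollaries}\label{S:applications}

From now on $K=\QQ$.

\begin{lemma}\label{L:distance}
Let $\Delta\in\ZZ[x_1,\ldots,x_n]$ have degree $D\geq1$. There is a constant $c_0>0$ such that for all $u\in\ZZ^n$ with $\Delta(u)\neq0$, we have
\[
\frac{R(u)}{Q(u)}\geq\frac{\Delta(u)^\flat}{c_0\,\norm u^{D-1}}.
\]
\end{lemma}
\begin{proof}
Write $|z|$ for the maximum norm of $z\in\CC^n$. Choose $c_0$ so that $|\Delta(u)|\leq c_0\norm u^D$, and so that $|\Delta(u+z)-\Delta(u)|\leq c_0|z|\,\norm u^{D-1}$ whenever $|z|\leq\norm u$. If $\Delta(u+z)=0$, then one of these two inequalities gives $|z|\geq|\Delta(u)|/(c_0\norm u^{D-1})$. This is a lower bound for $R(u)$, and $|\Delta(u)|=\Delta(u)^\flat\,Q(u)$.
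\end{proof}

The discriminant $\Delta$ of forms of degree $d$ in $k+2$ variables is a primitive integral polynomial of degree $(k+2)(d-1)^{k+1}$ in the coefficients. The universal hypersurface is smooth and proper over $\calU_1$, cf.~\cite{Dem12}.

\begin{proof}[Proof of Corollary~\ref{C:hypersurfaces}]
The middle cohomology of the universal hypersurface gives a representation $\pi_1(\calU_\ell)\to\GL_r(\ZZ_\ell)$. Part (i) follows from Theorem~\ref{T:criterion} and Lemma~\ref{L:distance}.

For (ii), apply the same argument with $\ell=2$ to $H^2(X_{\Qbar},\ZZ_2(1))$, increasing $c$ as needed. The class of a divisor has finite orbit under $G_\QQ$, and hence under the geometric monodromy group. For $d\geq4$, this group acts irreducibly and with infinite image on the primitive cohomology, cf.~\cite{Bea86}. The primitive classes with finite orbit form a subrepresentation with finite image, which must therefore be zero. So every divisor class is proportional to the hyperplane class.
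\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:hyperelliptic}]
Let $A\to U$ be the Jacobian of the universal curve $y^2=f(x,1)$. By A'Campo \cite{AC79}, its topological monodromy group contains the principal congruence subgroup of level $2$ of $\Sp_{2g}(\ZZ)$. Thus $\Gamma_\ell^\geo=\Sp_{2g}(\ZZ_\ell)$ for odd $\ell$. This group is topologically generated by transvections, and hence by its pro-$\ell$ subgroups. By Lemma~\ref{L:distance} and Theorem~\ref{T:abelian}(i), it lies in the Galois image. The multiplier is the cyclotomic character, which is surjective over $\QQ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:plane}]
Let $A\to U$ be the Jacobian of the universal smooth plane curve of degree $d$. Since $d$ is even, its topological monodromy group is $\Sp_{2g}(\ZZ)$ by Beauville \cite{Bea86}. By Lemma~\ref{L:distance}, condition (\ref{E:flat}) with a suitable constant implies (\ref{E:hypothesis}). As in the previous proof, Theorem~\ref{T:abelian}(i) shows that the $\ell$-adic Galois image of $J$ contains $\Sp_{2g}(\ZZ_\ell)$, now for every prime $\ell$.

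For a curve of genus $g\geq3$ over $\QQ$, the representation $\rho_J$ is surjective as soon as its image modulo $\ell$ contains $\Sp_{2g}(\FF_\ell)$ for all primes $\ell$, by \cite[Proposition~2.1]{Zyw15}. Therefore $\rho_J(G_\QQ)=\GSp_{2g}(\Zhat)$.
\end{proof}

\end{document}
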